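\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Pee}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\nuc}{\nu_{\rm crit}}

\title{Percolation at the threshold in the hyperbolic plane:\\ giant components of complex networks\\ and uniqueness on surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two models on the hyperbolic plane exactly at their threshold for global connectivity. The first is the network model of Krioukov et al.\ with uniformly distributed points. We prove a law of large numbers for its largest component at every temperature below $1/2$, also after bond percolation. At temperature zero, Fountoulakis and M\"uller conjectured that a giant component exists at the critical point. We show that there is none if the temperature is close to $1/2$, or if edges are retained with small probability.

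The same method shows that every closed hyperbolic surface group has Cayley graphs on which bond percolation has infinitely many infinite clusters at the uniqueness threshold $p_u$. On the standard Cayley graph there is exactly one, by a theorem of Benjamini and Schramm. Hence uniqueness at $p_u$ depends on the generating set, and is not a quasi-isometry invariant.

\medskip\noindent
\texttt{keywords}: random graphs, hyperbolic plane, giant component, uniqueness threshold

\noindent\emph{2020 AMS Subj.\ Class.}: 05C80, 60K35; 20F65, 82B43
\end{abstract}

\section{Introduction}

A basic question about any percolation model is whether the large component is already present at the threshold for its appearance. In the Erd\H os--R\'enyi graph it is not. In one-dimensional long-range percolation with inverse-square decay it is, as Aizenman and Newman~\cite{AN} discovered.

The hyperbolic plane $\Hy$ has appeared to be a second home for this phenomenon. Benjamini and Schramm~\cite{BS01} proved that on planar hyperbolic lattices the infinite cluster is unique already at the threshold for uniqueness. Fountoulakis and M\"uller~\cite{FM} conjectured that the hyperbolic model of complex networks has a giant component at its critical point.

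In both settings, two paths that cross must belong to the same component. One may wonder whether this matters, or whether the behaviour at the threshold is decided by the large-scale geometry alone. We show that it matters, both for networks and for Cayley graphs.

\subsection{The Krioukov--Papadopoulos--Kitsak--Vahdat--Bogu\~n\'a model}

Fix $\nu>0$, a temperature $0\le T<1/2$ and a retention probability $0<p\le1$. Put $R=2\log(N/\nu)$ and choose $N$ points independently and uniformly from a disk of radius $R$ in $\Hy$. Join two points at distance $d$, independently of all other pairs, with probability $p\,\varphi(e^{(d-R)/2})$, where
\[
\varphi(t)=\frac1{1+t^{1/T}}\quad(T>0),\qquad \varphi=\mathbf 1_{[0,1]}\quad(T=0).
\]
We denote this graph by $G(N;\nu,T,p)$. For $p=1$ it is the model of Krioukov et al.~\cite{KPKVB} with degree exponent $3$. For $p<1$ it is bond percolation on that model.

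The general model has a further parameter $\alpha$ for the radial distribution, and ours is the case $\alpha=1$. For $T=0$ and $p=1$, Bode, Fountoulakis and M\"uller~\cite{BFM} showed that this is the only case in which the existence of a giant component depends on $\nu$. Still for $T=0$ and $p=1$, the paper~\cite{FM} establishes a law of large numbers and a critical value of $\nu$, and states the conjecture mentioned above.

For $0<T<1/2$, Gracar, L\"uchtrath and M\"onch~\cite{GLMn} showed that the associated infinite model has a non-trivial threshold. Above temperature $1/2$ long edges dominate, and continuity results are available from the method of Berger~\cite{Berger}; see M\"onch~\cite{Monch}. That method does not apply below $1/2$. For a related scale-invariant model on the line, Gracar and Lees~\cite{GL} recently reported numerical evidence of a jump.

\subsection{The uniqueness threshold}

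For Bernoulli bond percolation on a Cayley graph, $p_u$ is the infimum of the parameters at which there is almost surely exactly one infinite cluster. The question of what happens at $p_u$ itself goes back to Benjamini and Schramm~\cite{BS96}.

Uniqueness holds at $p_u$ on every planar, non-amenable, transitive graph with one end~\cite{BS01}; see also Lalley~\cite{Lalley}. This includes the standard Cayley graph of the fundamental group of a closed orientable surface of genus at least two. Uniqueness fails at $p_u$ on the product of a regular tree with $\Z$~\cite{Schonmann}, on other non-amenable products~\cite{Peres}, on Kazhdan groups~\cite{LS}, and on groups with suitable normal or weakly normal subgroups~\cite{GT,HP}. To our knowledge, no group was known to exhibit both behaviours.

\subsection{Results}

Let $\mathcal C_{(1)}$ and $\mathcal C_{(2)}$ be the two largest components of $G(N;\nu,T,p)$.

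\begin{theorem}\label{thm:net}
For all $\nu>0$, $0\le T<1/2$ and $0<p\le1$ there is a constant $c=c(\nu,T,p)$ such that
\[
|\mathcal C_{(1)}|/N\to c\qquad\text{and}\qquad|\mathcal C_{(2)}|/N\to0\qquad\text{in probability.}
\]
It has the following properties.
\begin{enumerate}
\item[(i)] There is $\nuc=\nuc(T,p)\in(0,\infty)$ such that $c=0$ for $\nu<\nuc$ and $c>0$ for $\nu>\nuc$.
\item[(ii)] There are absolute constants $p_0>0$ and $T_0<1/2$ such that, if $p\le p_0$ or $T\ge T_0$, then
\[
c(\nuc,T,p)=\lim_{\nu\downarrow\nuc}c(\nu,T,p)=0 .
\]
\end{enumerate}
\end{theorem}

Thus the jump conjectured in~\cite{FM} does not persist throughout the range $T<1/2$, nor under bond percolation on the zero-temperature graph. We do not address the original case $T=0$, $p=1$ of the conjecture.

For the second result, let $\Lambda$ be a cocompact discrete group of orientation-preserving isometries of $\Hy$, and let $o\in\Hy$ have trivial stabiliser. For large $r$, the set $\{g\ne1:d(o,go)\le r\}$ generates $\Lambda$. Let $G_r$ be the corresponding Cayley graph.

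\begin{theorem}\label{thm:group}
For all sufficiently large $r$, Bernoulli bond percolation on $G_r$ with parameter $p_u(G_r)$ almost surely has infinitely many infinite clusters.

In particular, the fundamental group of a closed orientable surface of genus at least two has one finite generating set for which uniqueness holds at $p_u$, and another for which it fails.
\end{theorem}

\subsubsection*{Notation}
An event holds \emph{a.a.s.}\ if its probability tends to one, and $X_n=o_p(n)$ means that $X_n/n\to0$ in probability. The letters $C$ and $\kappa$ denote positive constants whose values may change from line to line.

\subsubsection*{Tools and outline}
In both models we show that global connectivity is an open condition on the parameter, so that it cannot hold at the threshold. There are three steps.

First, path counting shows that the threshold is not too small. At the threshold, therefore, neighbouring regions of $\Hy$ are joined by very many edges. Second, global connectivity implies connectivity inside a vertical column of the half-plane. With high probability this is witnessed by a bounded part of the column, so it survives a small decrease of the parameter. Third, we place such columns side by side. Some of them fail, but the edges above them are numerous enough to repair the failures.

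Section~\ref{sec:cells} contains the third step, which is common to both theorems. Sections~\ref{sec:cont} and~\ref{sec:transfer} prove Theorem~\ref{thm:net}. Section~\ref{sec:group} proves Theorem~\ref{thm:group} and uses only Section~\ref{sec:cells}.

The finite-size strategy is classical; see for instance~\cite{Berger}. The continuum model, the dissection into cells and the use of crossing edges follow~\cite{FM}. Crossings by short edges are used as in~\cite{FM,DGT}. The path decomposition in Lemma~\ref{lem:sub} comes from~\cite{GLMr}. Lemma~\ref{lem:glue} is an infinite-volume version of the minimal-path gluing argument developed for slabs in~\cite{DST,NTW}.

\section{A dissection into cells}\label{sec:cells}

Consider a random graph whose vertex set is deterministic or a Poisson process, and whose edges are independent given the vertices. Fix an integer $D\ge9$ and disjoint regions $Q_{j,i}$, for $j\ge0$ and $i\in\Z$, called \emph{cells}. The cell $Q_{j,i}$ has \emph{level} $j$, and the \emph{children} of $Q_{j+1,i}$ are $Q_{j,Di},\dots,Q_{j,Di+D-1}$. Two cells of the same level are \emph{close} if their indices $i$ differ by $1$ or $2$.

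Each cell of level $0$ lies in a region called its \emph{column}. The columns are disjoint from each other and from the cells of positive level. Certain non-empty finite subsets of each cell are declared \emph{dense}, in such a way that finite supersets of dense sets are dense. We consider three hypotheses.
\begin{itemize}
\item[\bf(H0)] For each cell $Q$ of level $0$, with probability at least $1-\eps$ some component of the graph induced on its column contains a dense subset of $Q$.
\item[\bf(H1)] Given dense sets of vertices in two close cells, the probability that there is no edge between them is at most $\eps$.
\item[\bf(H2)] Given dense sets of vertices in all but at most one of the children of a cell $Q$, the vertices of $Q$ with a neighbour in one of these sets form a dense set with probability at least $1-\eps$.
\end{itemize}

\begin{lemma}\label{lem:crit}
Suppose that (H0)--(H2) hold with $\eps=10^{-5}D^{-2}$. Then any two cells of level $0$ meet a common infinite component with probability at least $3/4$.
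\end{lemma}

\begin{proof}
We define sets $S(Q)$ and declare cells alive or dead, one level at a time. A cell is \emph{fed} if it has level $0$ or has at most one dead child.

On level $0$, let $S(Q)$ be a dense set as in (H0), chosen as a function of the column. If there is none, let $S(Q)=\emptyset$. For a fed cell of positive level, let $S(Q)$ consist of its vertices that have a neighbour in $S(Q')$ for some alive child $Q'$.

A fed cell $Q$ is \emph{blocked} if one of the following holds:
\begin{itemize}
\item $S(Q)$ is not dense;
\item $S(Q)$ is dense, and some close fed cell $Q'$ to its right has a dense set $S(Q')$ with no edge to $S(Q)$.
\end{itemize}
A cell is \emph{alive} if it is fed and not blocked, and \emph{dead} otherwise.

Consecutive alive children of a fed cell are close, so their sets are joined by an edge. By induction, if $Q$ is alive, then $S(Q)$ and the sets of all its alive children lie in one component. Draw $Q_{j,i}$ as the rectangle $[iD^j,(i+1)D^j]\times[j,j+1]$. Then alive cells that share a side have their sets in the same component.

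On each level, reveal first the sets $S(Q)$ and then the edges between close cells. Different cells use different edges in these two steps. So (H0)--(H2) show that any $k$ given cells are all blocked with probability at most $(3\eps)^k$.

Call a set of cells \emph{$*$-connected} if the union of its closed rectangles is connected. A rectangle touches at most $D+6\le2D$ others, so a given cell lies in at most $(2eD)^k$ $*$-connected sets of size $k$.

A dead cell that is not blocked has two dead children. Starting from a finite $*$-connected set of dead cells, add such children repeatedly. We obtain a finite $*$-connected set in which every unblocked cell has two children. At least half of its cells are therefore blocked. Put $\beta=4eD\sqrt{3\eps}<1/10$. It follows that a given cell lies in a $*$-connected set of at least $k$ dead cells with probability at most
\begin{equation}\label{eq:peierls}
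\sum_{n\ge k}(2eD)^n2^n(3\eps)^{n/2}=\frac{\beta^k}{1-\beta}.
\end{equation}

In particular there is almost surely no infinite $*$-connected set of dead cells. By planar duality, the alive cells then form at most one infinite side-connected cluster. If a cell $Q$ of level $0$ is not in such a cluster, then some $*$-connected set of dead cells meets level $0$ and contains $Q$ or an ancestor of $Q$. If that cell has level $j$, the set has at least $j+1$ cells. Summing~\eqref{eq:peierls} over $j$ bounds the probability of this event by $\beta/(1-\beta)^2<1/8$.
\end{proof}

\begin{lemma}\label{lem:complete}
Suppose that each cell contains at least $k$ vertices, or a Poisson number with mean at least $k$. Suppose that two vertices are joined with probability at least $q$ whenever their cells are close, or are parent and child. Call a set dense if it has at least $k/4$ elements. If $qkD\ge8$, then (H1) and (H2) hold with
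\[
\eps=e^{-qk^2/16}+e^{-k/16}.
\]
\end{lemma}

\begin{proof}
(H1) is immediate. In (H2), each vertex of $Q$ independently finds a neighbour with probability at least $1-e^{-q(D-1)k/4}\ge1/2$. Now apply Chernoff's bound.
\end{proof}

\section{A continuum percolation model}\label{sec:cont}

Take a Poisson process on $\R\times[1,\infty)$ with intensity $\mu=\lambda m^{-2}\,dx\,dm$. A vertex $v=(x_v,m_v)$ has \emph{position} $x_v$ and \emph{mass} $m_v$. Join $u$ and $v$ independently with probability $p\,\varphi(t(u,v))$, where
\[
t(u,v)=\frac{|x_u-x_v|}{\sqrt{m_um_v}} .
\]
This defines a locally finite graph $\Gamma_\lambda$. The \emph{length} of an edge $uv$ is $|x_u-x_v|$. Put $s=1/T$ if $T>0$, and $s=3$ if $T=0$. Then $s>2$ and
\[
\varphi(t)\ge\tfrac12\quad(t\le1),\qquad\varphi(t)\le\min\{\tfrac12,t^{-s}\}\quad(t>1).
\]

Add a vertex at position $0$ whose mass has density $m^{-2}$. Let $\theta_k(\lambda)$ be the probability that its component has at least $k$ vertices, and let $\theta(\lambda)=\lim_k\theta_k(\lambda)$. Let $V_\infty$ be the set of vertices in infinite components. By the Mecke formula and the ergodic theorem, $V_\infty$ has density $\lambda\theta$ along the line. Likewise, the vertices in components of size at least $k$ have density $\lambda\theta_k$. We say that $\Gamma_\lambda$ \emph{percolates} if $\theta(\lambda)>0$.

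By superposition, $\theta$ is non-decreasing in $\lambda$. It is also right-continuous. Indeed, a finite component acquires no new neighbour when $\lambda$ is increased by a sufficiently small amount.

\subsection{Absence of percolation at low intensity}

\begin{lemma}\label{lem:sub}
If $\lambda\le\lambda_0:=p^{-4/5}/1600$, then $\Gamma_\lambda$ does not percolate.
\end{lemma}

\begin{proof}
We have $p\varphi(t)\le\min\{1,(t/p^{4/5})^{-5/4}\}$. After rescaling positions, it suffices to treat the graph with $\lambda\le1/1600$ and edge probabilities
\[
\psi(u,v)=\min\{1,t(u,v)^{-5/4}\}.
\]
This graph is locally finite, and $\int\psi(u,v)\,dx_v=10\sqrt{m_um_v}$.

Call a self-avoiding path \emph{admissible} if $t>1$ for every two non-consecutive vertices on it. Pairs with $t\le1$ are always adjacent, so shortest paths are admissible. An infinite component therefore contains an infinite admissible path.

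For added vertices $u,v$, let $\sigma_n(u,v)$ be the expected number of admissible paths from $u$ to $v$ that have at most $n$ edges and whose inner vertices are lighter than both ends. Cutting at the heaviest inner vertex and applying the Mecke formula gives
\[
\sigma_{n+1}(u,v)\le\psi(u,v)+\mathbf 1_{\{t(u,v)>1\}}\int_{m_z\le m_u\wedge m_v}\sigma_n(u,z)\sigma_n(z,v)\,\mu(dz).
\]
Suppose that $t(u,v)>1$, and put $d=|x_u-x_v|$. The region $|x_z-x_u|\ge d/2$ contributes at most
\[
\lambda\int_0^{m_v}\Big(\frac{2\sqrt{m_um}}{d}\Big)^{5/4}10\sqrt{m_vm}\,\frac{dm}{m^2}\le200\lambda\,\psi(u,v)
\]
to $\int_{m_z\le m_u\wedge m_v}\psi(u,z)\psi(z,v)\,\mu(dz)$. The same bound holds for the region $|x_z-x_v|\ge d/2$. By induction, $\sigma_n\le2\psi$ for all $n$.

Cut a path at its successive record masses. Since $\int_{m_v>m_u}2\psi(u,v)\,\mu(dv)=40\lambda$, the expected number of admissible paths from $u$ that end at their $k$th record is at most $(40\lambda)^k\to0$. Hence no admissible path has infinitely many records.

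It remains to exclude an infinite admissible path from a vertex $u$ whose other vertices are all lighter than $u$. Cut a finite path of this kind at the heaviest vertex after $u$, then at the heaviest vertex after that one, and so on. The expected number of such finite paths is at most
\[
\sum_{k\ge1}\sqrt{m_u}\,\frac{(20\lambda\log m_u)^k}{k!}<\infty .
\]
So almost surely there are only finitely many.
\end{proof}

\subsection{Finitary approximation of the infinite component}

In this subsection, constants may depend on $\lambda$, $T$ and $p$. Let $\Gamma^L$ be the subgraph formed by the vertices of mass at most $L$ and the edges of length at most $L$ between them. We use repeatedly that $\int_1^Lm^{s/2-2}\,dm=O(L^{s/2-1})$.

\begin{lemma}\label{lem:arm}
Fix $A\ge1$. Consider the vertices $v\in V_\infty$ with $x_v\in[0,1]$ that are not joined in $\Gamma^L$ to any $w$ with $|x_w-x_v|>AL$. Their expected number tends to zero as $L\to\infty$.
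\end{lemma}

\begin{proof}
Let $\mathcal F_L$ be the $\sigma$-field generated by $\Gamma^L$, and let $B$ be the set of vertices of $\Gamma^L$ with $|x|\le2AL$. Put
\[
\Sigma_1=\sum_{u\in B}\ \sum_{\substack{m_w\le L\\|x_w-x_u|>L}}\varphi(t(u,w)),\qquad
\Sigma_2=\int_{m_z>L}\min\Big\{1,\sum_{u\in B}\varphi(t(u,z))\Big\}\mu(dz).
\]
Then $\Ee\Sigma_1=O(L\cdot L^{1-s}\cdot L^{s-2})=O(1)$. In $\Sigma_2$, the points with $|x_z|\le4A\sqrt{m_zL}$ have total intensity $O(1)$. For the other points the inner sum has mean $O((m_zL/x_z^2)^{s/2})$, and this has integral $O(1)$. Hence $\Ee\Sigma_2=O(1)$ as well.

Let $v$ be the $i$th lightest vertex with position in $[0,1]$, when it exists. Suppose that $m_v\le L$ and that the $\Gamma^L$-component of $v$ lies in $B$. If no further edge of $\Gamma_\lambda$ touches $B$, then $v\notin V_\infty$. Therefore
\[
\Pee(v\notin V_\infty\mid\mathcal F_L)\ge e^{-2\Sigma_1-\Sigma_2}.
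\]
By L\'evy's zero--one law, the left-hand side tends to zero almost surely on $\{v\in V_\infty\}$. Since $2\Sigma_1+\Sigma_2$ is tight, the probability that $v\in V_\infty$ and its $\Gamma^L$-component lies in $B$ tends to zero. Sum over $i$ by dominated convergence.
\end{proof}

The next lemma replaces the planarity that is available at temperature zero. For $M>L$, call $x\in\R$ \emph{covered} if every edge of $\Gamma^L$ passing over $x$ has an endpoint $w$ with $|x_w-x|\le\sqrt{m_wM}$.

\begin{lemma}\label{lem:cover}
A given point fails to be covered with probability at most $C(L/M)^{s/2-1}$.
\end{lemma}

\begin{proof}
An offending edge with masses $m'\le m$ has length at least $\sqrt{mM}$. The expected number of such edges over $x$ is at most
\[
2\lambda^2\int_1^L\int_1^m\int_{\sqrt{mM}}^\infty\xi\Big(\frac{mm'}{\xi^2}\Big)^{s/2}d\xi\,\frac{dm'}{m'^2}\,\frac{dm}{m^2}
\le CM^{1-s/2}\int_1^Lm^{s/2-2}\,dm .\qedhere
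\]
\end{proof}

\begin{lemma}\label{lem:giant}
Suppose that $\Gamma_\lambda$ percolates, and fix $a>0$. Let $\mathcal C_n$ be the largest component of the graph induced on $[0,n)\times[1,an)$. Then $\mathcal C_n$ and $\{v\in V_\infty:0\le x_v<n\}$ differ in $o_p(n)$ vertices.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$ with $2\delta^2<a$, and put $M=\delta^2n$ and $L=\eta M$. By Lemma~\ref{lem:cover} and Markov's inequality, we can fix $\eta\in(0,1)$ so that, with probability at least $1-\delta$, the uncovered part of $[0,n]$ has length at most $\delta n/2$.

Since $V_\infty\neq\emptyset$, Lemma~\ref{lem:arm} shows that a.a.s.\ a path of $\Gamma^L$ crosses at least one of the intervals $[n,2n]$ and $[-2n,-n]$. These two events are independent and equally likely, so each holds a.a.s. By translation invariance, a.a.s.\ $\Gamma^L$ contains a path $P$ inside $[0,n)$ that spans $[L,n-L]$.

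By Lemma~\ref{lem:arm} again, all but $o_p(n)$ of the vertices $v\in V_\infty$ with position in $[2\delta n,(1-2\delta)n]$ have the following property. There is a path $P_v$ from $v$ in $\Gamma^L$, inside $[0,n)$, that spans an interval $I_v\subseteq[L,n-L]$ of length $\delta n$.

Condition on $\Gamma^L$, assume that $P$ exists and that the uncovered part is as small as above, and let $v$ have this property. If $x\in I_v$ is covered, then a vertex at position $x$ with mass in $[M,2M]$ has $t\le1$ with some vertex of $P$ and with some vertex of $P_v$. It is adjacent to both paths with probability at least $p^2/4$. The number of vertices joining the two paths in this way dominates a Poisson variable of mean
\[
\frac{\lambda}{2M}\cdot\frac{\delta n}2\cdot\frac{p^2}4=\frac{\lambda p^2}{16\delta}.
\]
So $v$ is connected to $P$ inside $[0,n)\times[1,an)$ with conditional probability at least $1-e^{-\lambda p^2/(16\delta)}$.

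Apply Markov's inequality and let $\delta\downarrow0$. We find that one component of the induced graph contains all but $o_p(n)$ of the vertices of $V_\infty$ in $[0,n)$. The vertices in finite components of $\Gamma_\lambda$ of size at least $k$ have density $\lambda(\theta_k-\theta)$, which tends to zero as $k\to\infty$. Hence this component has only $o_p(n)$ vertices outside $V_\infty$, and all other components have $o_p(n)$ vertices.
\end{proof}

\subsection{The critical point}

\begin{lemma}\label{lem:open}
The following hold.
\begin{enumerate}
\item[(i)] For all $T<1/2$ and $p>0$, the graph $\Gamma_\lambda$ percolates when $\lambda$ is large.
\item[(ii)] There are $p_0>0$ and $T_0<1/2$ with the following property. If $p\le p_0$ or $T\ge T_0$, and $\Gamma_\lambda$ percolates, then $\Gamma_{\lambda'}$ percolates for some $\lambda'<\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\ell_j=\ell D^j$. We use the cells
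\[
Q_{j,i}=[i\ell_j,(i+1)\ell_j)\times[a\ell_j,a'\ell_j),
\]
where $a<a'\le Da$ and $\ell\ge1/a$. The column of $Q_{0,i}$ is $[i\ell,(i+1)\ell)\times[1,a'\ell)$. Both $\mu$ and $t$ are invariant when positions and masses are multiplied by a common factor. So the estimates for (H1) and (H2) will not depend on $j$ or $\ell$. Write $\eps=10^{-5}D^{-2}$.

\smallskip\noindent\emph{First choice of cells.} Take $a=\sqrt D$ and $a'=2\sqrt D$. Then $t\le1$ for two vertices in one cell, in close cells, or in a parent and its child. A cell contains $\lambda/(2\sqrt D)$ vertices on average. So Lemma~\ref{lem:complete} applies with $q=p/2$ and any $k\le\lambda/(2\sqrt D)$.

For (i), take $D=9$ and $k=\lambda/6$. As $\lambda\to\infty$, the vertices of a cell a.a.s.\ form a dense set and induce a connected graph. Thus (H0)--(H2) hold for large $\lambda$, and Lemma~\ref{lem:crit} gives percolation.

For small $p$, take $D=\lceil p^{-1/2}\rceil$ and $k=\lambda_0/(2\sqrt D)$. Then $k$, $qk^2$ and $qkD$ are of order $p^{-11/20}$, $p^{-1/10}$ and $p^{-1/20}$, respectively. Hence there is $p_0>0$ such that, for $p\le p_0$ and all $\lambda\ge\lambda_0$, (H1) and (H2) hold with $\eps/2$ in place of $\eps$.

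\smallskip\noindent\emph{Second choice of cells.} Now let $p\ge p_0$, and take $a=D^{-1/2}$ and $a'=D^{-1/4}$. Give a vertex $v$ in a cell of level $j$ the weight $g_v=m_v/\ell_j$. The expected total weight of a cell is $\frac\lambda4\log D$. Call a set dense if its weight is at least
\[
w=\frac{\log D}{32\cdot1600}.
\]
Choose $T_0=T_0(D)<1/2$ so that $(3\sqrt D)^{1/T_0-2}\le2$, and let $T\ge T_0$.

For $u,v$ in close cells we have $t(u,v)\le t^*:=3/\sqrt{g_ug_v}$, and $1\le t^*\le3\sqrt D$. They are therefore joined with probability at least
\[
\tfrac12p_0(t^*)^{-1/T}\ge\tfrac14p_0(t^*)^{-2}=p_0g_ug_v/36 .
\]
So the failure probability in (H1) is at most $e^{-p_0w^2/36}$.

For (H2), consider a vertex of $Q$ that lies above a child carrying a dense set. It has $t\le1$ with every member of that set, and there are at least $wD^{1/4}$ members. For large $D$ it finds a neighbour with probability at least $1/2$. The vertices that find a neighbour thus form a Poisson process of expected weight at least $\frac\lambda{16}\log D\ge2w$, for all $\lambda\ge\lambda_0$. Individual weights are at most $D^{-1/4}$, so Chernoff's bound gives a failure probability of at most $e^{-wD^{1/4}/4}$.

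Both failure probabilities are $o(D^{-2})$. We fix $D$ so large that they are at most $\eps/2$. This fixes $T_0$.

\smallskip\noindent\emph{Verification of (H0).} Suppose that $\Gamma_\lambda$ percolates, so that $\lambda>\lambda_0$ by Lemma~\ref{lem:sub}. Use whichever choice of cells applies. By (H2) and scaling, the full vertex set of a cell is dense with probability at least $1-\eps/2$.

Let $\mathcal C_\ell$ be the largest component in $[0,\ell)\times[1,a\ell)$. For fixed $K$, let $N_K(x)$ count its vertices with position in $[x-K,x+K]$. The vertices of $Q_{0,0}$ are independent of $\mathcal C_\ell$, and their expected number does not depend on $\ell$. Once $K\le\sqrt{a\ell}$, the expected number of them with no neighbour in $\mathcal C_\ell$ is at most
\[
\frac C\ell\,\Ee\int_0^\ell(1-p/2)^{N_K(x)}\,dx .
\]
By Lemma~\ref{lem:giant}, the upper limit of this expression as $\ell\to\infty$ is at most $C\,\Ee(1-p/2)^{Y_K}$, where $Y_K$ counts the vertices of $V_\infty$ with position in $[-K,K]$. This tends to zero as $K\to\infty$.

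We can therefore fix $\ell$ so that the event in (H0) has probability strictly greater than $1-\eps$. It depends only on a region of finite intensity, so its probability is continuous in $\lambda$. Hence (H0)--(H2) hold at some $\lambda'\in(\lambda_0,\lambda)$, and Lemma~\ref{lem:crit} applies.
\end{proof}

\section{Transferring to $G(N;\nu,T,p)$: proof of Theorem~\ref{thm:net}}\label{sec:transfer}

Put $\lambda=\nu/\pi$ and $c(\nu,T,p)=\theta(\lambda)$. Property (i) follows from Lemmas~\ref{lem:sub} and~\ref{lem:open}(i) and monotonicity. Property (ii) follows from Lemma~\ref{lem:open}(ii) and right-continuity. It remains to prove the law of large numbers.

It suffices to show that, for all fixed $\delta>0$ and $k$, a.a.s.
\begin{enumerate}
\item[(a)] some component has at least $(\theta-\delta)N$ vertices;
\item[(b)] at most $(\theta_k+\delta)N$ vertices lie in components of size at least $k$.
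\end{enumerate}
Let $G_{\rm Po}$ be the graph with a Poisson number $Z$ of points, of mean $N$. Adding points preserves (a), and deleting points preserves (b). Both $\Pee(Z\le N)$ and $\Pee(Z\ge N)$ tend to $1/2$. So, as in~\cite{FM}, it suffices to prove (a) and (b) for $G_{\rm Po}$.

Send the point with polar coordinates $(r,\vartheta)$ to $(x,m)=(\vartheta e^{R/2}/2,\ e^{R-r})$. The positions then range over an interval $W$ of length $n=\pi e^{R/2}=N/\lambda$. It is shown in~\cite[Section~4.2]{FM} that the image of the vertex set of $G_{\rm Po}$ can be coupled with a Poisson process of intensity $\mu$ on $W\times[1,e^R]$ so that the two coincide a.a.s. We decide the edges of $G_{\rm Po}$ and of $\Gamma_\lambda$ with one common uniform variable for each pair.

For two points at distance $d$ with angle $\Delta$ between them, the hyperbolic cosine rule reads
\begin{equation}\label{eq:cos}
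2\cosh d=2\cosh(r-r')+4\sinh r\sinh r'\sin^2(\Delta/2).
\end{equation}
It gives $e^{d-R}\le t^2+\zeta$, where $\zeta=e^{-R}(m/m'+m'/m)$. For masses at most $n$ we have $\zeta=o(1)$, and
\[
\int_0^\infty\big(\varphi(t)-\varphi(\sqrt{t^2+\zeta})\big)\,dt\le C\zeta .
\]
This bound is immediate for $T=0$. For $T>0$ it holds because the derivative of $z\mapsto\varphi(\sqrt z)$ is $O(\min\{1,z^{-2}\})$. The expected number of edges of $\Gamma_\lambda$ inside $W\times[1,n)$ that are missing from $G_{\rm Po}$ is therefore at most
\[
Cne^{-R}\int_1^n\!\!\int_1^n\sqrt{mm'}\,\frac m{m'}\,\frac{dm\,dm'}{m^2m'^2}=O(n^{-1/2}).
\]
A.a.s.\ there is no such edge, and (a)\ follows from Lemma~\ref{lem:giant}.

For (b), note that a.a.s.\ no vertex has $r<1$. For $r,r'\ge1$, equation~\eqref{eq:cos} gives $e^{d-R}\ge\kappa\bar t^{\,2}$, where $\bar t$ is defined like $t$ but with the distance on a circle of length $n$. Thus both edge probabilities are at most $C\min\{1,\bar t^{-s}\}$. This bound is integrable over the circular displacement and the two masses, uniformly in $n$, because $\int_1^\infty m^{-3/2}\,dm<\infty$.

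For fixed masses and fixed $x-x'\ne0$, equation~\eqref{eq:cos} also gives $e^{d-R}\to t^2$. By dominated convergence, $G_{\rm Po}$ has only $o_p(n)$ edges that are not in $\Gamma_\lambda$. Adding an edge increases the number of vertices in components of size at least $k$ by at most $2k$. So (b) follows from the ergodic theorem for $\Gamma_\lambda$. \qed

\section{Surface groups: proof of Theorem~\ref{thm:group}}\label{sec:group}

We identify $G_r$ with the graph on the orbit $V=\Lambda o$ in which points at distance at most $r$ are adjacent. Edges are drawn as geodesic segments. The percolation parameter is denoted by $q$, and $\tau_q(u,v)$ is the probability that $u$ and $v$ are connected. We use three known facts.
\begin{itemize}
\item The number of infinite clusters is almost surely constant, and equals $0$, $1$ or $\infty$~\cite{NS}.
\item We have $p_u<1$, since $\Lambda$ is finitely presented and has one end~\cite{BB}.
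\item There is a unique infinite cluster if and only if $\inf_{u,v}\tau_q(u,v)>0$. One direction is Harris' inequality, and the other is \cite[Theorem~4.1]{LS}.
\end{itemize}

We work in upper half-plane coordinates $(x,y)$, in which
\begin{equation}\label{eq:uhp}
2\cosh d=\frac{(x-x')^2}{yy'}+\frac y{y'}+\frac{y'}y .
\end{equation}
Everything below holds for each choice of such coordinates. The constants $b$, $C$ and $\kappa$ depend only on $\Lambda$ and $o$.

The set $V$ is separated, and it meets every ball of some fixed radius. Hence there is $b\ge2$ such that a rectangle $[x,x+\ell)\times[y,by)$ contains at most $C(1+\ell/y)$ vertices. If $\ell\ge by$, its interior contains at least $\ell/(2by)$ vertices.

\subsection{The cells}

\begin{lemma}\label{lem:pu}
For large $r$, we have $p_u\ge\kappa r^{-1}e^{-r/2}$.
\end{lemma}

\begin{proof}
By~\eqref{eq:uhp}, a neighbour $v$ of $u$ satisfies $|x_u-x_v|\le e^{r/2}\sqrt{y_uy_v}$ and $e^{-r}\le y_v/y_u\le e^r$. So at most $C(1+e^{r/2}b^{-i/2})$ neighbours have $y_v/y_u\in[b^i,b^{i+1})$. Summing over the $O(r)$ possible values of $i$ gives
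\[
\sum_{v\sim u}\sqrt{y_v/y_u}\le Cre^{r/2}.
\]
Suppose that $qCre^{r/2}\le1/2$. Summing over walks shows that $\tau_q(u,v)\sqrt{y_v/y_u}\le2^{1-h}$, where $h$ is the graph distance between $u$ and $v$. Any two points lie on a common horocycle, so we may choose coordinates with $y_u=y_v$. Hence $\inf\tau_q=0$.
\end{proof}

Put $D=\lceil r^4\rceil$ and $\ell_j=\frac12e^{r/2}D^{j-1/2}$, and define
\[
Q_{j,i}=[i\ell_j,(i+1)\ell_j)\times[D^j,bD^j)\qquad(j,i\in\Z).
\]
Negative levels are used only for the next lemma and its applications. The column of $Q_{0,i}$ is $[i\ell_0,(i+1)\ell_0)\times(0,b)$. The interior of each cell contains at least $k=e^{r/2}/(4b\sqrt D)$ vertices, and we call a set dense if it has at least $k/4$ elements.

Let $r$ be large. By~\eqref{eq:uhp}, two vertices are adjacent if they lie in one cell, in close cells, or in a parent and its child. For $q\ge p_u/2$, Lemma~\ref{lem:pu} gives $qkD\ge\kappa r$ and $k\ge qk^2\ge r$. By Lemma~\ref{lem:complete},
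\begin{equation}\label{eq:H12}
\text{(H1) and (H2) hold with $\eps=10^{-5}D^{-2}$ for all $q\ge p_u/2$.}
\end{equation}

A vertex in a cell \emph{descends} if it starts an infinite open path in which each step goes into a child of the current cell, other than the first or last child.

\begin{lemma}\label{lem:desc}
For large $r$ and $q\ge p_u/2$, each vertex in a cell descends with probability at least $1-e^{-\kappa r}$.
\end{lemma}

\begin{proof}
A vertex has an open edge into a given child cell with probability at least $\rho=1-(1-q)^k$, and $\rho D\ge\kappa r$. Explorations from different children use disjoint sets of edges. Let $\eta_n$ be the supremum, over all vertices in cells, of the probability that there is no such path of length $n$. Then $\eta_0=0$ and $\eta_{n+1}\le(1-\rho(1-\eta_n))^{D-2}$. By induction, $\eta_n\le e^{-\rho(D-2)/2}\le1/2$ for all $n$.
\end{proof}

\subsection{Uniqueness inside a column}

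In this subsection $q=p_u$, and \emph{we assume that there is almost surely a unique infinite cluster}.

An \emph{$\eta$-crossing} of a bounded interval $I$ is an open path that starts to the left of $I$, ends to the right of $I$, and has all its vertices at height less than $\eta$.

\begin{lemma}\label{lem:cross}
Almost surely, every bounded interval has an $\eta$-crossing for every $\eta>0$.
\end{lemma}

\begin{proof}
Let $X(I)$ be the event that $I$ has an $\eta$-crossing for every $\eta>0$. This is a tail event, so its probability is $0$ or $1$.

Fix a small $\eta$. Apply Lemma~\ref{lem:desc} to infinitely many low cells lying over disjoint intervals. It shows that almost surely both $[0,1]\times(0,\eta)$ and $[10,11]\times(0,\eta)$ contain infinite open paths.

Close all edges that touch the finite set $Z=V\cap([-20,20]\times[\eta,e^r\eta])$. The resulting law is absolutely continuous with respect to the original one, so the infinite cluster is still unique. Hence the two paths are joined by an open path that avoids $Z$.

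Follow this path from $[0,1]\times(0,\eta)$ until its first vertex with $|x|>5$. It stays below height $\eta$, since a step from a height below $\eta$ to a height at least $\eta$ would land in $Z$. So $[2,4]$ or $[-4,-2]$ has an $\eta$-crossing. Letting $\eta\downarrow0$, we see that $\Pee(X(I_0))=1$ for one of these two intervals $I_0$.

Now let $I$ be a bounded interval, and let $I^+$ be a compact interval containing its closure in its interior. Pairs of fixed points of hyperbolic elements of $\Lambda$ are dense in $\partial\Hy\times\partial\Hy$. So some $g\in\Lambda$ maps $I^+$ into the interior of $I_0$. The map $g^{-1}$ extends continuously to the boundary near $g(I^+)$. Therefore, for each $\eta$, the image under $g^{-1}$ of a sufficiently low crossing of $I_0$ contains an $\eta$-crossing of $I$. The law of percolation is $\Lambda$-invariant, so $\Pee(X(I))=1$. It suffices to apply this to countably many intervals.
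\end{proof}

Paths that cross need not be connected. The next lemma lets us connect them without increasing $q$. For $S\subseteq F'\subseteq V$, let $\mathcal K(S)$ be the set of vertices joined to $S$ by an open path inside $F'$.

\begin{lemma}\label{lem:glue}
Let $a\in F\subseteq F'\subseteq V$ and $S\subseteq F'$. Let $E$ be the event that $a\notin\mathcal K(S)$ and $a$ starts an infinite self-avoiding open path in $F$. Almost surely on $E$, some such path has only finitely many vertices that are adjacent in $G_r$ to $\mathcal K(S)$.
\end{lemma}

\begin{proof}
At each vertex, order its neighbours uniformly at random, independently of everything else. Build a path $\gamma$ from $a$ as follows. At each step, move to the first neighbour for which the path so far extends to an infinite self-avoiding open path in $F$.

Call an ordered pair $(z,w)$ a \emph{contact} if $E$ holds, $z\in\gamma$, $w\in\mathcal K(S)$, and $w$ is the last neighbour in the order at $z$. The edge $zw$ is then closed.

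We claim that opening this edge does not change $\gamma$. Before $\gamma$ reaches $z$, any extension that uses the new edge must first visit $z$. It can be diverted along $\gamma$ from the first vertex at which it meets the remaining part of $\gamma$, so no new choice becomes available. At $z$, the new choice comes last. After $z$, the edge cannot be used. This proves the claim.

In the new configuration, $a$ is connected to $S$ inside $F'$. On every self-avoiding open path that realises this connection, $z$ is the last vertex of $\gamma$ and $w$ is the next vertex. So the pair $(z,w)$ can be recovered from the new configuration and the orders. The images of the events $\{(z,w)\text{ is a contact}\}$ under opening $zw$ are therefore disjoint. It follows that
\[
\frac q{1-q}\sum_{(z,w)}\Pee\big((z,w)\text{ is a contact}\big)\le1 .
\]
In particular there are almost surely only finitely many contacts.

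Now condition on a configuration in $E$. When $\gamma$ arrives at a vertex, the order at that vertex has not yet been used. If the vertex is adjacent to $\mathcal K(S)$, it produces a contact with conditional probability at least $1/\deg(G_r)$. By the conditional Borel--Cantelli lemma, $\gamma$ visits only finitely many such vertices.
\end{proof}

\begin{lemma}\label{lem:column}
Let $I$ be a compact interval inside a bounded open interval $I'$, and let $h>0$. Almost surely, any two infinite self-avoiding open paths in $I\times(0,h)$ are connected inside $I'\times(0,h)$.
\end{lemma}

\begin{proof}
Let $F$ and $F'$ be the sets of vertices in these two regions. We begin with a geometric observation.

If two edges $uu'$ and $vv'$ meet at a point, then each has an endpoint within distance $r/2$ of that point. These two endpoints are equal or adjacent in $G_r$. An infinite self-avoiding path in $F$ stays in the strip above $I$, and its height tends to zero. For small $\eta$ it must therefore meet every $\eta$-crossing of $I$ in the plane. We conclude:
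\begin{quote}
$(\ast)$ If a set contains an $\eta$-crossing of $I$ for every $\eta>0$, then every infinite self-avoiding path in $F$ has infinitely many vertices in or adjacent to that set.
\end{quote}

Let $S_-$ and $S_+$ be the sets of vertices of $F'$ to the left and to the right of $I$. Edges at height below $\eta$ have horizontal extent at most $e^{r/2}\eta$. So, for small $\eta$, each $\eta$-crossing of $I$ contains one that lies in $F'$. By Lemma~\ref{lem:cross}, both $\mathcal K(S_-)$ and $\mathcal K(S_+)$ contain $\eta$-crossings for every $\eta$. By $(\ast)$ and Lemma~\ref{lem:glue}, almost surely every infinite self-avoiding open path in $F$ is connected inside $F'$ to both $S_-$ and $S_+$.

This conclusion also holds with $h$ replaced by any rational $\eta\in(0,h)$. Suppose that $a'$ starts an infinite self-avoiding open path in $F$. A tail of this path lies in $I\times(0,\eta)$, and so is connected to both sides of $I$ inside $I'\times(0,\eta)$. Hence $\mathcal K(\{a'\})$ contains an $\eta$-crossing of $I$ for every $\eta$.

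Apply $(\ast)$ and Lemma~\ref{lem:glue} once more, with $S=\{a'\}$. Almost surely, every vertex $a$ that starts an infinite self-avoiding open path in $F$ belongs to $\mathcal K(\{a'\})$.
\end{proof}

\subsection{Conclusion of the proof}

Take $r$ large and $\eps=10^{-5}D^{-2}$. By Lemma~\ref{lem:desc}, there are infinite clusters at $p_u$. Suppose, for a contradiction, that there is exactly one.

Let $Q$ be a cell of level $0$, and let $I'$ be the interior of its horizontal interval. Let $I$ be the closure of the union of the intervals of its children other than the first and last. By Lemma~\ref{lem:desc} and Markov's inequality, at least half of the vertices in the interior of $Q$ descend, except with probability $2e^{-\kappa r}$. For large $r$ this is less than $\eps$. After their first step, the descending paths lie in $I\times(0,b)$. By Lemma~\ref{lem:column}, they are all connected inside $I'\times(0,b)$.

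Consequently there is a \emph{finite} set $F$ of vertices in the interior of the column with the following property. With probability strictly greater than $1-\eps$, some open cluster of the graph induced on $F$ contains at least $k/4$ vertices from the interior of $Q$.

The same set $F$ works for all parameters close to $p_u$. It also works when $Q$ and its column are moved by an isometry close to the identity. Over all choices of coordinates, the cells of level $0$ with their columns are the images of a single one under the orientation-preserving isometries of $\Hy$. These isometries form a compact space modulo $\Lambda$. Hence there is one $q\in(p_u/2,p_u)$ at which (H0) holds for every cell of level $0$ and every choice of coordinates. By~\eqref{eq:H12}, Lemma~\ref{lem:crit} applies at this $q$.

Given $u,v\in V$, choose coordinates in which both have height $1$, so that both lie in cells of level $0$. These two cells are connected by an open path with probability at least $3/4$. Each cell is a clique of $G_r$, and its size is at most some constant $K=K(r)$. Harris' inequality gives
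\[
\tau_q(u,v)\ge\tfrac34\,q^{2K}.
\]
So the infinite cluster is unique at $q<p_u$, which is a contradiction. There are therefore infinitely many infinite clusters at $p_u$.

The fundamental group of a closed orientable surface of genus at least two acts freely and cocompactly on $\Hy$. Its standard Cayley graph is planar, non-amenable and one-ended, so it has a unique infinite cluster at $p_u$ by~\cite{BS01}. This gives the last assertion of the theorem. \qed

\section{Discussion}

In the hyperbolic plane, the behaviour at the threshold is not determined by the large-scale geometry. When neighbouring regions are joined by many edges at the threshold, global connectivity survives a decrease of the parameter, and so it cannot hold at the threshold itself.

Our constants $p_0$ and $T_0$ are far from optimal. The proof says nothing about the order of the transition when $p=1$ and $T$ is small. In that regime it is rare for two edges to cross without being connected, and we expect a jump. Together with Theorem~\ref{thm:net}, this suggests that the order of the transition changes at an intermediate temperature.

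\begin{conjecture}
There is $T_*\in(0,1/2)$ such that $c(\nuc,T,1)>0$ for $0<T<T_*$ and $c(\nuc,T,1)=0$ for $T_*<T<1/2$.
\end{conjecture}

It would also be interesting to know how fast $c$ vanishes as $\nu\downarrow\nuc$ in Theorem~\ref{thm:net}(ii), and whether every non-amenable finitely generated group with one end has a Cayley graph on which uniqueness fails at $p_u$.

\end{document}
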